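\documentclass[a4paper,10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\uu}{\mathbf u}
\newcommand{\vv}{\mathbf v}
\newcommand{\ee}{\mathbf e}
\newcommand{\ph}{\boldsymbol\varphi}
\newcommand{\Ss}{\mathbb S}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathcal C}
\newcommand{\Rz}{\mathcal R}
\newcommand{\mm}{\mathfrak m}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\step}[1]{\medskip\noindent$\bullet$ {\bf #1}}

\title{\bf Soliton resolution for weak solutions\\ to the viscous compressible self-gravitating flows}
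\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the large-time behaviour of every finite-energy weak solution to the 3-D Navier--Stokes--Poisson system in the whole space, with pressure $K\rho^\gamma$ and $\gamma>3/2$. No smallness, symmetry or regularity is assumed. As $t\to\infty$, the density splits into a fixed, at most countable family of Lane--Emden stars, which move apart from each other, and a remainder which vanishes in $L^q$ for $1<q<\gamma$. The convergence holds for all large times and not only along a sequence. The main new estimate bounds the mass flux through the atmosphere of a star by the viscous dissipation itself, rather than by its square root. It follows that every cloud of negative energy forms a star. In addition, every spherically symmetric solution converges to the Lane--Emden star which carries the whole mass. The resolution also holds for heat-conducting flows that satisfy a finite dissipation condition.
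\end{abstract}

\section{Introduction and general setting}

\subsection{Problem statement}

A cloud of viscous gas which moves under its own gravity is described by the \emph{Navier--Stokes--Poisson} system
\begin{align}
&\partial_t\rho+\Div(\rho\uu)=0,\label{cont}\\
&\partial_t(\rho\uu)+\Div(\rho\uu\otimes\uu)+\nabla p(\rho)=\Div\Ss+\rho\nabla\Psi,\label{mom}\\
&\Psi=g\,|x|^{-1}*\rho,\qquad\text{so that}\quad-\Delta\Psi=4\pi g\rho.\label{pois}
\end{align}
Here $\rho$ is the density, $\uu$ the velocity, $g>0$ the gravitational constant, and
\begin{equation}\label{stress}
\Ss=\mu\Big(\nabla\uu+\nabla^\top\uu-\frac23\Div\uu\,\mathbb I\Big)+\eta\Div\uu\,\mathbb I.
\end{equation}
There is no container. The equations hold in $(0,\infty)\times\R^3$, the mass $M=\int\rho$ is finite, and $\uu$ vanishes at infinity. The energy is
\[
E(t)=\int_{\R^3}\Big(\frac12\rho|\uu|^2+\frac{p(\rho)}{\gamma-1}-\frac12\rho\Psi\Big)(t,x)\,dx,
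\]
where $p(\rho)=K\rho^\gamma$. We ask what such a cloud becomes as $t\to\infty$.

\subsection{Bibliographic comments and main goal of our work}

Global weak solutions for large data and $\gamma>3/2$ come from the theory of P.-L. Lions \cite{Lions} and of Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP}. Self-gravitating fluids in unbounded domains were treated by Ducomet et al.\ \cite{DFPS}; see also \cite{DNV} for the spherically symmetric case. Without gravity, the threshold $3/2$ has recently been lowered \cite{HPZ,LZ}, but we stay in the classical range. Heat-conducting stars were studied by Ducomet and Feireisl \cite{DF}, and in prescribed moving domains by Bhandari, Huang and Ne\v casov\'a \cite{BHN}. The latter paper is the starting point of the present one. These works construct the motion of a gaseous star, but they do not identify its final state.

The results on the final state that we know of need a given force, symmetry or smallness. Feireisl and Petzeltov\'a \cite{FP} proved that weak solutions driven by a given potential force converge to an equilibrium. Ducomet and Zlotnik \cite{DZ} obtained stabilization of spherically symmetric self-gravitating flows around a rigid core. Rein \cite{Rein} and Luo and Smoller \cite{LS} proved orbital stability of energy-minimizing stars. Luo, Xin and Zeng \cite{LXZ1,LXZ2} proved asymptotic stability of Lane--Emden stars for the free boundary problem, under small radial perturbations.

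For general data in $\R^3$, the cloud may break into several bodies, and some gas may leave to infinity. The natural statement is then a \emph{soliton resolution}, in the sense known from wave equations \cite{DKM} and geometric flows \cite{JLS}, with the Lane--Emden stars as solitons. Our goal is to prove it for all weak solutions. To the best of our knowledge, this is the first description of the final state of \eqref{cont}--\eqref{pois} in $\R^3$ for arbitrary large data without symmetry.

A decomposition along a \emph{sequence} of times can be obtained from known tools: the time shifts of \cite{FP}, concentration compactness, and the symmetry theorem of Carrillo, Hittmeir, Volzone and Yao \cite{CHVY}. The difficulty is that the stars could depend on the sequence. The Lane--Emden stars form a continuum, so they could keep exchanging mass, or evaporate and form again. The energy fixes only one function of their masses, and no local energy inequality is available for weak solutions.

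Let $\eps^2$ be the dissipation during a time interval of fixed length. The obvious bound for the mass which leaves a star during this interval is $C\eps$, and this is not summable in time. We improve it to $C\eps^2$ in two steps.
\begin{itemize}
\item A thin atmosphere cannot carry its own weight. An iteration of De Giorgi type turns this fact into the \emph{linear} bound $C\eps$ for the mass in a shell around the star.
\item We then test the momentum equation with the Stokes flow generated by the weight of the atmosphere. This field is solenoidal, so the pressure enters only through a cut-off. The Oseen kernel is positive, as is familiar from sedimentation. We obtain the bound $C\eps$ for the $\dot H^{-1}$ norm of the truncated density, which is the norm dual to that of the velocity.
\end{itemize}

\subsection{Hypothesis}

\noindent$\bullet$ {\bf Pressure and viscosity.} We assume
\begin{equation}\label{hyp}
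p(\rho)=K\rho^\gamma,\qquad K>0,\qquad\gamma>\frac32,\qquad\mu>0,\qquad\eta\ge0.
\end{equation}
The coefficients $\mu,\eta$ are constant, except in Theorem \ref{thm-heat}.

\medskip\noindent$\bullet$ {\bf Lane--Emden stars.} For each $m>0$ there is exactly one bounded, radial, non-increasing solution $Q_m$ of
\begin{equation}\label{static}
\nabla p(Q)=Q\,\nabla\big(g|x|^{-1}*Q\big)
\end{equation}
with mass $m$; see \cite{Chandra}. It is continuous, and $\{Q_m>0\}$ is a ball of finite radius $R_m$. By scaling and the virial identity, the profile and its energy $\mathcal E(m)$ satisfy
\begin{equation}\label{scal}
Q_m(x)=m^{\frac2{3\gamma-4}}Q_1\big(m^{\frac{2-\gamma}{3\gamma-4}}x\big),\qquad
\mathcal E(m)=-|\mathcal E(1)|\,m^{\frac{5\gamma-6}{3\gamma-4}}<0.
\end{equation}
We put $Q_0=0$ and $\mathcal Q=\{Q_m(\cdot-z):0\le m\le M,\ z\in\R^3\}$.

\section{Weak formulations}

We write $\|\cdot\|_q$ for the norm of $L^q(\R^3)$, and $D^{1,2}=\{v\in L^6:\nabla v\in L^2\}$. Let $\mathcal B$ be the set of all $b\in C^1[0,\infty)$ with $|b|_*:=\sup_z(|b(z)|+|zb'(z)|)<\infty$.

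\medskip\noindent{\bf I. Continuity equation.} We require
\begin{equation}\label{class}
0\le\rho\in C([0,\infty);L^1)\cap L^\infty(0,\infty;L^\gamma),\qquad\int\rho=M>0,\qquad\uu\in L^2(0,\infty;D^{1,2}).
\end{equation}
Equation \eqref{cont} holds in distributions, and so does its renormalized form
\begin{equation}\label{ren}
\partial_tb(\rho)+\Div(b(\rho)\uu)=\big(b(\rho)-\rho b'(\rho)\big)\Div\uu,\qquad b\in\mathcal B.
\end{equation}
It is enough to know \eqref{ren} when $b'$ has compact support, by dominated convergence.

\medskip\noindent{\bf II. Momentum equation.} We allow an additional pressure $\Pi$, which is zero for \eqref{mom}. For all $\ph\in C_c^\infty((0,\infty)\times\R^3;\R^3)$,
\begin{equation}\label{wmom}
\iint\Big(\rho\uu\cdot\partial_t\ph+(\rho\uu\otimes\uu-\Ss):\nabla\ph+(p(\rho)+\Pi)\Div\ph+\rho\nabla\Psi\cdot\ph\Big)=0.
\end{equation}

\noindent{\bf III. Energy inequality.} If $E_0$ is the energy of the initial data, then
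\begin{equation}\label{energy}
E(\tau)+\int_0^\tau\!\!\int\Ss:\nabla\uu\le E_0\qquad\text{for a.a. }\tau>0.
\end{equation}

\begin{defi}\label{def-weak}
A \emph{weak solution} is a pair $(\rho,\uu)$ satisfying I, II and III, with $\Pi=0$ and $\Ss$ given by \eqref{stress}.
\end{defi}

Since $\gamma>4/3$, the gravitational energy is dominated by the internal one. Thus the global bounds in \eqref{class} are the ones given by \eqref{energy}. Most of our proof uses only these bounds and not the form of the stress, so we introduce a larger class.

\begin{defi}\label{def-flow}
A \emph{flow with finite dissipation} is a quadruple $(\rho,\uu,\Ss,\Pi)$ satisfying I and II, with $0\le\Pi\in L^\infty(0,\infty;L^1)$ and $\Ss=\Ss_1+\Ss_2$, such that for some $D\in L^1(0,\infty)$
\begin{equation}\label{diss}
\|\nabla\uu(t)\|_2^2+\|\Ss_1(t)\|_2^2+\|\Ss_2(t)\|_{3/2}+\sup_{y\in\R^3}\Big(\int_{B_1(y)}\Pi(t)\Big)^2\le D(t)\quad\text{for a.a. }t.
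\end{equation}
\end{defi}

Every weak solution is such a flow, with $D=C\|\nabla\uu\|_2^2$.

\section{Main results}

\begin{theorem}[Soliton resolution]\label{thm-main}
Assume \eqref{hyp}. Let $\rho$ be the density of a weak solution or, more generally, of a flow with finite dissipation. Then there are $J\in\{0,1,2,\dots,\infty\}$, masses $m_1\ge m_2\ge\dots>0$ with $\sum_jm_j\le M$, and Lipschitz curves $x_j:[0,\infty)\to\R^3$ with $\dot x_j\in L^2(0,\infty)$, one for each finite $j\le J$, such that:
\begin{itemize}
\item[(a)] $|x_i(t)-x_j(t)|\to\infty$ as $t\to\infty$, for $i\ne j$;
\item[(b)] $\rho(t,x_j(t)+\cdot)\to Q_{m_j}$ in $L^q_\loc(\R^3)$ as $t\to\infty$, for $1\le q<\gamma$;
\item[(c)] for $1<q<\gamma$,
\[
\lim_{N\to J}\ \limsup_{t\to\infty}\Big\|\rho(t)-\sum_{j=1}^NQ_{m_j}(\cdot-x_j(t))\Big\|_q=0,
\]
where one takes $N=J$ if $J$ is finite.
\end{itemize}
For a weak solution we have in addition:
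\begin{itemize}
\item[(d)] $\sum_j\mathcal E(m_j)\le E_0$. If $E$ is non-increasing outside a null set of times, then, as $t\to\infty$ outside this set, $E(t)\to\sum_j\mathcal E(m_j)$, the kinetic energy tends to zero, and (c) holds also for $q=\gamma$.
\end{itemize}
\end{theorem}

\begin{corollary}[Bound clouds form stars]\label{cor}
If a weak solution has $E_0<0$, then $J\ge1$ and
\[
m_1\ge M\Big(\frac{E_0}{\mathcal E(M)}\Big)^{\frac{3\gamma-4}{2\gamma-2}}.
\]
\end{corollary}

In particular, any perturbation of $Q_M$ which is small in mass and energy converges, locally around a moving centre, to one Lane--Emden star of almost the same mass. Under spherical symmetry we can say more.

\begin{theorem}[Radial data of any size]\label{thm-rad}
Assume \eqref{hyp}. If a weak solution has the form $\rho=\rho(t,|x|)$, $\uu=\upsilon(t,|x|)x/|x|$, then $\rho(t)\to Q_M$ in $L^q(\R^3)$ as $t\to\infty$, for all $1\le q<\gamma$.
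\end{theorem}

Finally, consider a heat-conducting gas with absolute temperature $\theta$. We take constitutive relations of the type used in \cite{BHN}:
\begin{equation}\label{heat}
\begin{gathered}
p(\rho,\theta)=\theta^{5/2}P\big(\rho\theta^{-3/2}\big)+\frac a3\theta^4,\qquad0\le\mu(\theta),\eta(\theta)\le C(1+\theta),\\
0<\tfrac53P(Z)-ZP'(Z)\le CZ,\qquad\lim_{Z\to\infty}Z^{-5/3}P(Z)=p_\infty>0,\qquad a\ge0.
\end{gathered}
\end{equation}

\begin{theorem}[Cooling stars]\label{thm-heat}
Let $(\rho,\uu,\theta)$ satisfy I with $\gamma=5/3$, and the momentum equation with the pressure and the viscosities \eqref{heat}. Assume that
\begin{equation}\label{cool}
0\le\theta\in L^\infty(0,\infty;L^4)\cap L^2(0,\infty;D^{1,2}).
\end{equation}
Then (a)--(c) hold, with the Lane--Emden stars of the cold pressure $p_\infty\rho^{5/3}$.
\end{theorem}

\begin{remark}
We state what is not proved. Without symmetry, we do not decide whether $J=0$, $J\ge2$ or $\sum m_j<M$ actually occur. Theorem \ref{thm-heat} is conditional: we do not construct heat-conducting flows with the bounds \eqref{class} and \eqref{cool}. Also, in the Cauchy problem the viscosity acts in the vacuum too, so our model differs from the free boundary model of \cite{LXZ1,LXZ2}.
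\end{remark}

\section{Uniform bounds}

In this section and in Sections \ref{s-local}--\ref{s-concl} we fix a flow with finite dissipation and write $p=p(\rho)$. Constants may depend on $K,g,\gamma,M$ and $\sup_t\|\rho\|_\gamma$. For $\tau\ge3$ we set
\[
\eps(\tau)=\Big(\int_{\tau-3}^{\tau+3}D\,dt\Big)^{1/2},
\]
so that $\eps(\tau)\to0$ as $\tau\to\infty$. The H\"older, Sobolev and Hardy--Littlewood--Sobolev inequalities give
\begin{equation}\label{basic}
\|\rho\uu\|_1+\|\rho\uu\|_{6/5}\le C\sqrt D,\qquad\int\rho|\uu|^2\le CD,\qquad\|\rho\nabla\Psi\|_1\le C\|\rho\|_{3/2}^2\le C.
\end{equation}

\subsection{Approximate hydrostatic balance}

Fix $r\in[6,\infty)$ with $1/r\le2/3-1/\gamma$. This is possible because $\gamma>3/2$.

\begin{lemma}\label{lem-qs}
Let $\eps=\eps(\tau)$, and let $\ph$ vanish for $t$ outside a compact subset of $(\tau-3,\tau+3)$. Assume
\[
\ph\in L^\infty_t(L^6\cap L^\infty),\quad\nabla\ph\in L^\infty_t(L^2\cap L^r),\quad\Div\ph\in L^\infty_{t,x},\quad\partial_t\ph\in L^2_tL^6.
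\]
Then
\begin{equation}\label{qs}
\Big|\iint(p+\Pi)\Div\ph+\rho\nabla\Psi\cdot\ph\Big|\le C\eps\big(\|\nabla\ph\|_{L^2_tL^2}+\|\partial_t\ph\|_{L^2_tL^6}\big)+C\eps^2\|\nabla\ph\|_{L^\infty_t(L^2\cap L^r)}.
\end{equation}
\end{lemma}

\begin{proof}
By the choice of $r$, we have $\|\rho\uu\otimes\uu\|_{r'}\le C\|\uu\|_6^2\le CD$. Together with \eqref{diss} and \eqref{basic}, this bounds the inertial and viscous terms in \eqref{wmom} by the right-hand side of \eqref{qs}. The field $\ph$ is admissible in \eqref{wmom} after a cut-off at infinity and a mollification. Indeed, the approximations and their divergences converge boundedly almost everywhere, and $p+\Pi$ and $\rho\nabla\Psi$ are integrable.
\end{proof}

Let $\Rz=\nabla\Delta^{-1}$, and let $[\,\cdot\,]_\alpha$ be the H\"older seminorm in $x$. We use the standard bounds
\begin{equation}\label{riesz}
\|\Rz f\|_\infty\le C\|f\|_1^{1/3}\|f\|_\infty^{2/3},\qquad[\Rz f]_{1/2}\le C\|f\|_6,\qquad\|\nabla\Rz f\|_q\le C_q\|f\|_q\quad(1<q<\infty).
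\end{equation}
Let $b\in\mathcal B$ and let $\zeta=\zeta(x)$ be smooth and bounded. By \eqref{ren},
\begin{equation}\label{dtb}
\partial_t(\zeta b(\rho))=-\Div(\zeta b(\rho)\uu)+b(\rho)\uu\cdot\nabla\zeta+\zeta\big(b(\rho)-\rho b'(\rho)\big)\Div\uu.
\end{equation}
If $\zeta$ has compact support, or if $b$ vanishes near $0$, it follows that
\begin{equation}\label{dtR}
\|\partial_t\Rz[\zeta b(\rho)]\|_6\le C|b|_*\big(\|\zeta\|_\infty+\|\nabla\zeta\|_3\big)\sqrt D.
\end{equation}
Fix a smooth non-decreasing $b_1$ with $b_1=0$ on $[0,1/2]$ and $b_1=1$ on $[1,\infty)$, and put $b_\lambda(z)=b_1(z/\lambda)$. Then $|b_\lambda|_*$ does not depend on $\lambda$, and $b_\lambda(z)\le2z/\lambda$.

\subsection{The mass flux through the atmosphere}

Fix $m\in(0,M]$ and $R>0$; constants may now depend on them. We work near a point $(\tau,y)$, which we move to the origin, and write $\eps=\eps(\tau)$. For $0\le s\le1$ define
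\begin{gather*}
A(s)=\{(4-s)R<|x|<(6+s)R\},\qquad\C(s)=[-1-s,1+s]\times A(s),\\
F(s)=\sup_{|t|\le1+s}\int_{A(s)}\rho\,dx+\iint_{\C(s)}p.
\end{gather*}
Let $G_s$ be the field of the matter outside the shell, and $G_*$ the field of a point mass:
\[
G_s=g\,\nabla|x|^{-1}*\big(\rho1_{\R^3\setminus A(s)}\big),\qquad G_*=-\frac{gm}{|x|^2}\,\ee,\qquad\ee=\frac x{|x|}.
\]
With $c_0=gm/(200R^2)$ we have $|G_*|\ge4c_0$ on $A(1)$. Fix $\omega\in C_c^\infty(B_{11R/2})$ with $0\le\omega\le1$ and $\omega=1$ on $B_{9R/2}$.

\begin{proposition}\label{prop-flux}
There are $\delta\in(0,1)$ and $C$, independent of $(\tau,y)$, with the following property. If
\begin{equation}\label{H}
\eps\le\delta,\qquad F(1)\le\delta,\qquad|G_1-G_*|\le\delta\ \text{ on }\C(7/8),
\end{equation}
then
\begin{equation}\label{flux}
\sup_{|t|\le1}\int_{A(0)}\rho\,dx\le C\eps,\qquad\int_{-1}^1\Big|\int\rho\uu\cdot\nabla\omega\,dx\Big|\,dt\le C\eps^2.
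\end{equation}
\end{proposition}

We begin with two facts. First, \eqref{diss} gives $\iint_{\C(1)}\Pi\le C\eps$. Second, the gravity of the shell acts on the shell only at higher order: if $\ph$ is supported in $\C(s)$ and $\alpha\in\{1/2,1\}$, then
\begin{equation}\label{self}
\Big|\iint\rho\,(\nabla\Psi-G_s)\cdot\ph\Big|\le C\sup_t[\ph]_\alpha\,F(s)^{\frac{4+\alpha}3}.
\end{equation}
To see this, fix $t$ and symmetrize. The integral in $x$ equals
\[
-\frac g2\int_{A(s)}\int_{A(s)}\rho(x)\rho(x')\frac{(\ph(x)-\ph(x'))\cdot(x-x')}{|x-x'|^3}\,dx\,dx'.
\]
By the Hardy--Littlewood--Sobolev and H\"older inequalities, its modulus is at most
\[
C[\ph]_\alpha\|\rho\|^2_{L^{6/(4+\alpha)}(A(s))}\le C[\ph]_\alpha\Big(\int_{A(s)}\rho\Big)^{\frac{4+\alpha}3-\beta}\Big(\int_{A(s)}p\Big)^\beta,\qquad\beta=\frac{2-\alpha}{3(\gamma-1)}<1.
\]
Jensen's inequality in time gives \eqref{self}.

\begin{lemma}\label{lem-step}
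There is an absolute constant $\kappa\ge1$ such that the following holds. Let $0<h\le s\le1$, $X=F(s)\le1$, $\eps\le1$, and $|G_s-G_*|\le c_0$ on $\C(s-h/2)$. Then, for $0<\lambda\le1$,
\begin{align}
\iint_{\C(s-3h/4)}p\,1_{\{\rho\ge\lambda\}}&\le Ch^{-\kappa}\Big((X+\eps)(X/\lambda)^{1/3}+X^{3/2}+\eps^2\Big),\label{high}\\
F(s-h)&\le Ch^{-\kappa}\big(X^{7/6}+\eps\big).\label{onestep}
\end{align}
\end{lemma}

\begin{proof}
We may assume $X>0$. Write $\lesssim$ for an inequality up to $C$ times a fixed power of $1/h$. Put $\sigma_i=s-h/2-ih/8$ for $i=0,\dots,4$. All cut-off functions take values in $[0,1]$ and have gradients bounded by $C/h$.

\step{The pressure.} Let $\chi=1$ on $A(\sigma_1)$, with support in $A(\sigma_0)$. Let $\psi(t)\zeta(x)=1$ on $\C(\sigma_2)$, with support in $\C(\sigma_1)$. Put
\[
f=\zeta b_\lambda(\rho),\qquad\ph=\psi\chi\Rz f,\qquad\Div\ph=\psi f+\psi\nabla\chi\cdot\Rz f.
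\]
On the support of $\psi$ we have $0\le f\le1$ and $\|f\|_1\le2X/\lambda$. By \eqref{riesz} and \eqref{dtR},
\begin{gather*}
\|\Rz f\|_\infty+\|\nabla\ph\|_2\lesssim(X/\lambda)^{1/3},\qquad[\ph]_{1/2}+\|\nabla\ph\|_{L^2\cap L^r}\lesssim1,\\
\|\partial_t\ph\|_6\lesssim(X/\lambda)^{1/3}+\sqrt D.
\end{gather*}
We insert $\ph$ in \eqref{qs}. The terms with $\nabla\chi$ and with $G_s$ are $\lesssim(X+\eps)(X/\lambda)^{1/3}$. The rest of the gravitational term is $\lesssim X^{3/2}$, by \eqref{self}. Since $\Pi f\ge0$, we obtain \eqref{high}.

Now take $\lambda=X^{1/2}$. Where $\rho<\lambda$ we have $p\le KX^{(\gamma-1)/2}\rho$, and $(\gamma-1)/2>1/6$. Hence
\begin{equation}\label{allp}
\iint_{\C(\sigma_2)}p\lesssim X^{7/6}+\eps.
\end{equation}

\step{The mass.} Take a new cut-off $\psi\zeta$, equal to $1$ on $\C(\sigma_3)$ and supported in $\C(\sigma_2)$. Use $\ph=\psi\zeta\ee$ in \eqref{qs}. On its support, $-G_s\cdot\ee\ge3c_0$. By \eqref{self} and \eqref{allp},
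\[
\iint_{\C(\sigma_3)}\rho\lesssim\iint_{\C(\sigma_2)}(p+\Pi)+X^{5/3}+\eps\lesssim X^{7/6}+\eps.
\]
Finally, let $\zeta'=1$ on $A(\sigma_4)$, with support in $A(\sigma_3)$. By \eqref{cont} and \eqref{basic}, the oscillation of $\int\zeta'\rho\,dx$ over $|t|\le2$ is $\lesssim\eps$. So the bound on the time integral gives the same bound on the supremum, and \eqref{onestep} follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-flux}]\leavevmode

\step{Step 1. The linear bound $F(1/2)\le C\eps$.} Let $C_1$ be the constant in \eqref{onestep}, and put
\[
L=6\kappa,\qquad c_*=\frac{1-2^{-1/L}}8,\qquad c_1=\frac{c_*^\kappa}{4C_1}.
\]
If $\eps>c_1\delta$, the bound follows from $F(1)\le\delta$. Otherwise let $n\ge0$ be any integer with $\eps\le c_12^{-n}\delta$. Define
\[
s_{-1}=1,\qquad s_0=\frac34,\qquad s_{k+1}=s_k-h_k,\qquad h_k=c_*\big(2^{-k/L}+2^{-(n-k)/L}\big)\quad(0\le k<n).
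\]
Then $\sum h_k\le1/4$, so $s_n\ge1/2$. We show by induction that $F(s_k)\le2^{-k}\delta$ for $0\le k\le n$. This holds for $k=0$. Assume that it holds up to some $k<n$.

The difference $G_{s_k}-G_1$ is the field of the layers $A(s_{j-1})\setminus A(s_j)$, $0\le j\le k$. For $|t|\le1+s_k$, the $j$-th layer has mass at most $2^{1-j}\delta$. Its distance from $A(s_k-h_k/2)$ is at least $Rh_j/2$. Therefore, on $\C(s_k-h_k/2)$,
\[
|G_{s_k}-G_*|\le\delta+C\delta\sum_{j\ge0}2^{-j}2^{2j/L}\le c_0,
\]
if $\delta$ is small. So Lemma \ref{lem-step} applies. We use $h_k\ge c_*2^{-k/L}$ for the first term of \eqref{onestep} and $h_k\ge c_*2^{-(n-k)/L}$ for the second:
\[
F(s_{k+1})\le C_1c_*^{-\kappa}\Big(2^{k/6}(2^{-k}\delta)^{7/6}+2^{(n-k)/6}\eps\Big)\le\Big(C_1c_*^{-\kappa}\delta^{1/6}+\frac14\Big)2^{-k}\delta.
\]
This closes the induction for $\delta$ small, independently of $n$. Thus $F(1/2)\le2^{-n}\delta$. We take $n$ maximal, or let $n\to\infty$ if $\eps=0$, and obtain
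\begin{equation}\label{lin}
X:=F(1/2)\le C\eps.
\end{equation}
This contains the first estimate in \eqref{flux}.

\step{Step 2. The dense part.} The set $A(1)\setminus A(1/2)$ has mass at most $\delta$ and distance $R/8$ from $A(3/8)$. After decreasing $\delta$, we therefore have
\begin{equation}\label{G12}
|G_{1/2}-G_*|\le c_0\quad\text{on }\C(3/8).
\end{equation}
Apply \eqref{high} with $s=1/2$, $h=1/4$ and $\lambda=1$. By \eqref{lin}, $\iint_{\C(0)}p\,1_{\{\rho\ge1\}}\le C\eps^{4/3}$. Since $\rho^{6/5}=\rho^{2/5}(\rho^{4/3})^{3/5}$ and $\gamma\ge4/3$, H\"older's inequality gives
\begin{equation}\label{dense}
\int_{-1}^1\big\|\rho1_{\{\rho\ge1\}}\big\|^2_{L^{6/5}(A(0))}dt\le CX^{2/3}\iint_{\C(0)}p\,1_{\{\rho\ge1\}}\le C\eps^2.
\end{equation}

\step{Step 3. The dilute part.} Fix $T\in\mathcal B$ with $T(z)=z$ on $[0,1]$ and $0\le T(z)\le\min\{z,2\}$. Choose cut-offs as follows:
\begin{itemize}
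\item[--] $\zeta=1$ on $A(0)$, with support in $A(1/8)$;
\item[--] $\chi=1$ on $A(1/4)$, with support in $A(3/8)$;
\item[--] $\psi=1$ on $[-1,1]$, with support in $(-5/4,5/4)$.
\end{itemize}
Put
\[
f=\zeta T(\rho),\qquad\vv=\mathbb O*(f\ee),\qquad\mathbb O(z)=\frac1{|z|}\Big(\mathbb I+\frac{z\otimes z}{|z|^2}\Big),
\]
and
\[
\mathcal W(t)=\iint\frac{f(t,x)f(t,x')}{|x-x'|}\,dx\,dx'=4\pi\|f(t)\|^2_{\dot H^{-1}}.
\]
The Oseen kernel $\mathbb O$ is divergence free and maps $\dot H^{-1}$ into $D^{1,2}$. Multiplication by a function in $C_c^\infty$ is bounded on $\dot H^{-1}(\R^3)$. Moreover $0\le f\le2$ and $\|f\|_1\le X$, and \eqref{dtb} gives $\|\partial_tf\|_{\dot H^{-1}}\le C\sqrt D$. Hence, on the support of $\psi$,
\begin{equation}\label{vb}
\begin{gathered}
\Div\vv=0,\qquad\|\nabla\vv\|_2+\|\vv\|_6\le C\sqrt{\mathcal W},\qquad\|\partial_t\vv\|_6\le C\sqrt D,\\
\|\vv\|_\infty+\|\nabla\vv\|_\infty\le CX^{1/3},\qquad|\vv|\le CX\ \text{ on the support of }\nabla\chi.
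\end{gathered}
\end{equation}

We use $\ph=\psi^2\chi\vv$ in \eqref{qs}. By \eqref{vb}, the right-hand side is at most $C\eps(\int\psi^2\mathcal W)^{1/2}+C\eps^2$. The pressure term is
\[
\Big|\iint\psi^2(p+\Pi)\,\nabla\chi\cdot\vv\Big|\le C(X+\eps)X.
\]
By \eqref{self} with $\alpha=1$, the gravity of the shell contributes at most $CX^{1/3}X^{5/3}=CX^2$.

It remains to consider $G_{1/2}$. We have $\ee\cdot\mathbb O(z)\ee\ge1/|z|$, the operator norm of $\mathbb O(z)$ is $2/|z|$, and $|\ee(x)-\ee(x')|\le C|x-x'|$ on $A(1)$. So \eqref{G12} implies
\[
-G_{1/2}(t,x)\cdot\mathbb O(x-x')\,\ee(x')\ge\frac{2c_0}{|x-x'|}-C\qquad\text{for }x,x'\in A(3/8).
\]
Since $\chi\rho\ge f\ge0$, it follows that
\[
-\int\chi\rho\,G_{1/2}\cdot\vv\,dx\ge2c_0\mathcal W-CX^2.
\]
We collect the terms and use \eqref{lin} and Young's inequality. The result is
\begin{equation}\label{dilute}
\int\psi^2\mathcal W\,dt\le C\eps^2.
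\end{equation}

\step{Step 4. The flux.} The function $\uu\cdot\nabla\omega$ is supported in $A(0)$, and its $D^{1,2}$ norm is at most $C\sqrt D$. On $A(0)$ we have $0\le\rho-f\le\rho1_{\{\rho\ge1\}}$. Therefore
\[
\Big|\int\rho\uu\cdot\nabla\omega\,dx\Big|\le C\Big(\sqrt{\mathcal W}+\|\rho1_{\{\rho\ge1\}}\|_{L^{6/5}(A(0))}\Big)\sqrt D.
\]
The second estimate in \eqref{flux} follows from \eqref{dense} and \eqref{dilute}.
\end{proof}

\section{Passing to the limit $t\to\infty$}

\subsection{Local limits}\label{s-local}

The next lemma adapts the time-shift argument of \cite{FP}.

\begin{lemma}\label{lem-local}
Let $t_n\to\infty$, $y_n\in\R^3$ and $\rho_n(t,x)=\rho(t_n+t,y_n+x)$. Along a subsequence there is $Q\in\mathcal Q$, independent of time, such that
\[
\rho_n\to Q\ \text{ in }C([-3,3];L^q_\loc)\ \ (1\le q<\gamma),\qquad p(\rho_n)\to p(Q)\ \text{ in }L^1_\loc((-3,3)\times\R^3).
\]
We call $Q$ a \emph{local limit} along $(t_n,y_n)$.
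\end{lemma}

\begin{proof}
Let $b(z)=z/(1+z)$, and let $\zeta\in C_c^\infty(\R^3)$ and $\psi\in C_c^\infty(-3,3)$ be non-negative. By \eqref{cont} and \eqref{dtb}, the oscillations in time of $\int\zeta\rho_n$ and $\int\zeta b(\rho_n)$ are $O(\eps(t_n))$. Along a subsequence we thus have
\[
\rho_n(t)\rightharpoonup Q\ \text{ in }L^\gamma,\qquad b(\rho_n(t))\overset*\rightharpoonup\bar b\ \text{ in }L^\infty,
\]
uniformly in $t$, where $Q$ and $\bar b$ do not depend on $t$. Also $\int Q\le M$. By concavity $\bar b\le b(Q)$, so $\bar b=b(\bar z)$ with $0\le\bar z\le Q$.

The fields $\ph_n=\psi\Rz[\zeta(b(\rho_n)-\bar b)]$ tend to zero uniformly, because $\Rz$ is compact from $L^6(\operatorname{supp}\zeta)$ to $L^\infty$. By \eqref{riesz} and \eqref{dtR}, the norms on the right of \eqref{qs} stay bounded. The term with $\Pi$ is $O(\eps(t_n))$. Hence $\iint\psi\zeta p(\rho_n)(b(\rho_n)-\bar b)\to0$. As $p(\bar z)\in L^1$, we get
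\[
\iint\psi\zeta\,\big(p(\rho_n)-p(\bar z)\big)\big(b(\rho_n)-b(\bar z)\big)\to0.
\]
Both $p$ and $b$ are strictly increasing, so $\rho_n\to\bar z$ locally in measure. Therefore $\bar z=Q$ and $\bar b=b(Q)$. It follows that, uniformly in $t$,
\[
\int\frac{\zeta\,(\rho_n-Q)^2}{(1+Q)^2(1+\rho_n)}\,dx=\int\zeta\big(b(Q)+b'(Q)(\rho_n-Q)-b(\rho_n)\big)\,dx\to0.
\]
With the bound in $L^\gamma$, this gives the first convergence.

Next use $\ph=\psi\Rz[\zeta b_k(\rho_n)]$ with $k$ large. By \eqref{riesz}, $\|\ph\|_\infty\le Ck^{-1/3}$. So \eqref{qs} and \eqref{basic} give
\[
\limsup_{n\to\infty}\iint\psi\zeta\,p(\rho_n)1_{\{\rho_n\ge k\}}\le Ck^{-1/3}.
\]
Thus the pressures are locally equi-integrable, and the second convergence follows.

Finally, $\rho_n\to Q$ in $L^{3/2}_\loc$, and the matter at distance more than $L$ creates a field of size at most $gM/L^2$. So the gravitational fields converge in $L^3_\loc$ to the field of $Q$. Now \eqref{qs} with a fixed test function shows that $Q$ solves \eqref{static}. By Lemma \ref{lem-class}, $Q\in\mathcal Q$.
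\end{proof}

\subsection{Persistence of the stars}

\begin{proposition}\label{prop-pers}
Let $t_n\to\infty$ and $\rho(t_n,y_n+\cdot)\to Q_m$ in $L^1_\loc$, with $m>0$. Put $R=R_m$ and
\[
d(t,y)=\|\rho(t,y+\cdot)-Q_m\|_{L^1(B_{8R})}.
\]
For large $n$ there are numbers $m^n\to m$ and Lipschitz curves $z^n:[t_n,\infty)\to\R^3$, with $z^n(t_n)=y_n$ and $\dot z^n\in L^2$, such that
\begin{itemize}
\item[(i)] for each fixed $n$, $\rho(t,z^n(t)+\cdot)\to Q_{m^n}$ in $L^1_\loc$ as $t\to\infty$;
\item[(ii)] $\sup_{t\ge t_n}d(t,z^n(t))\to0$ as $n\to\infty$.
\end{itemize}
\end{proposition}

\begin{proof}
We use $\delta$, $\omega$ and $A(s)$ from Proposition \ref{prop-flux}, for these values of $m$ and $R$.

\step{Step 1. Good points.} Suppose that $Q_{m_i}(\cdot-z_i)\in\mathcal Q$ tends to $Q_m$ in $L^1(B_{8R})$. Then $m_i$ stays away from zero, so the radii and the centres $z_i$ are bounded. Every limit point of $(m_i,z_i)$ must be $(m,0)$. Hence there is $\delta_1>0$ such that each $Q_{m'}(\cdot-z)\in\mathcal Q$ within distance $\delta_1$ of $Q_m$ in $L^1(B_{8R})$ has the following properties:
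\begin{equation}\label{near}
\text{its support lies in }B_{2R},\quad m'\ge\frac m2,\quad|z|\le\frac R4,\quad\text{its field is within }\frac\delta2\text{ of }G_*\text{ on }A(1).
\end{equation}
Call $(\tau,y)$ \emph{good} if $d(\tau,y)\le\delta_1$. Every local limit along good points satisfies \eqref{near}. Along such a convergent sequence $F(1)\to0$, and $G_1$ converges uniformly on $\C(7/8)$ to the field of the limit.

Arguing by contradiction with Lemma \ref{lem-local}, we find $T_0$ such that every good point with $\tau\ge T_0$ has two properties. First, \eqref{H} holds there, and hence so does \eqref{flux}. Second, the measure $\omega(\cdot-y)\rho(\tau+1)$ has mass at least $m/4$, and its barycentre is within $R/2$ of $y$.

\step{Step 2. Tracking.} Fix $n$ large, and put $\tau_k=t_n+k$, $\eps_k=\eps(\tau_k)$ and $z_0=y_n$. As long as $(\tau_k,z_k)$ is good, define
\[
z_{k+1}=\text{the barycentre of }\omega(\cdot-z_k)\rho(\tau_{k+1}).
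\]
Whenever $z_k$ is defined, let $\mu_k=\int\omega(x-z_k)\rho(\tau_k,x)\,dx$. By Lemma \ref{lem-local}, $z_1-z_0\to0$ and $\mu_0,\mu_1\to m$ as $n\to\infty$.

Let $k\ge1$, and let $(\tau_k,z_k)$ be good. The first moment of $\omega(\cdot-z_{k-1})\rho(\tau_k)$ about $z_k$ is zero. Since $|z_k-z_{k-1}|\le R/2$, the cut-offs centred at $z_{k-1}$ and $z_k$ differ only in $z_k+A(0)$. By \eqref{flux}, replacing the first by the second changes the moment by at most $C\eps_k$. By \eqref{cont} and \eqref{basic}, replacing $\tau_k$ by $\tau_{k+1}$ changes it by at most $C\eps_k$ as well. Hence
\begin{equation}\label{dz}
|z_{k+1}-z_k|\le C\eps_k.
\end{equation}
Both estimates in \eqref{flux} now give
\begin{equation}\label{dmu}
\begin{aligned}
|\mu_{k+1}-\mu_k|&\le\int_{\tau_k}^{\tau_{k+1}}\Big|\int\rho\uu\cdot\nabla\omega(x-z_k)\,dx\Big|\,dt+C|z_{k+1}-z_k|\int_{z_k+A(0)}\rho(\tau_{k+1})\,dx\\
&\le C\eps_k^2.
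\end{aligned}
\end{equation}
Moreover $\sum_k\eps_k^2\le6\int_{t_n-3}^\infty D\,dt$. Thus, as $n\to\infty$,
\begin{equation}\label{unif}
\mu_k\to m\quad\text{and}\quad z_{k+1}-z_k\to0,\qquad\text{uniformly over all good }k.
\end{equation}

\step{Step 3. The tracking never stops.} For each $n$ choose any good index $k=k(n)$. Let $Q_{m'}(\cdot-z)$ be a local limit along $(\tau_k,z_k)$. By \eqref{near}, $\omega=1$ on its support. Hence $m'=\lim\mu_k$ and $z=\lim(z_{k+1}-z_k)$. By \eqref{unif}, $m'=m$ and $z=0$. Since the choice of $k(n)$ was arbitrary,
\[
\sup\big\{d(t,y):\ k\text{ good},\ \tau_k\le t\le\tau_{k+1},\ y\in[z_k,z_{k+1}]\big\}\to0\qquad\text{as }n\to\infty.
\]
For large $n$, a good index is therefore followed by a good one, and all indices are good. Let $z^n$ be the piecewise linear curve with $z^n(\tau_k)=z_k$. Then (ii) holds, and $\dot z^n\in L^2\cap L^\infty$ by \eqref{dz}.

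Now fix $n$. By \eqref{dmu}, $\mu_k$ converges to some $m^n$, and $m^n\to m$ by \eqref{unif}. The same identification, this time with $k\to\infty$, shows that $Q_{m^n}$ is the only local limit along $(\tau_k,z_k)$. This proves (i).
\end{proof}

\subsection{Proof of the resolution}\label{s-concl}

We prove (a)--(c) of Theorem \ref{thm-main}.

\step{Step 1. The family of stars.} Call $(m,x)$ a \emph{star} if $m>0$, the curve $x$ is Lipschitz with $\dot x\in L^2(0,\infty)$, and $\rho(t,x(t)+\cdot)\to Q_m$ in $L^1_\loc$ as $t\to\infty$.

Let $(m,x)$ and $(m',x')$ be stars. If $x'(t_n)-x(t_n)\to z\in\R^3$ along some $t_n\to\infty$, then $Q_m(\cdot+z)=Q_{m'}$, so $z=0$ and $m=m'$. By continuity of the curves, $|x(t)-x'(t)|$ therefore tends either to $0$ or to $\infty$. In the first case we call the stars equivalent.

Finitely many inequivalent stars occupy disjoint balls at large times, so their masses add up to at most $M$. Hence only finitely many classes have mass above a given positive number. Choose one representative $(m_j,x_j)$ of each class, in the order of non-increasing mass. This gives (a) and, by interpolation, (b).

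\step{Step 2. There are no other local limits.} We claim:
\begin{equation}\label{exh}
\text{if }|y_n-x_j(t_n)|\to\infty\text{ for every }j,\text{ then every local limit along }(t_n,y_n)\text{ is }0.
\end{equation}
Otherwise, after passing to a subsequence and shifting $y_n$ by a fixed vector, we are in the setting of Proposition \ref{prop-pers}. Each $(m^n,z^n)$, extended as a constant to $t<t_n$, is a star, and $m^n\ge m/2$ for large $n$. Along a subsequence, all of them are equivalent to one and the same $(m_j,x_j)$. Then $m_j=m$, and
\[
\sup_{t\ge t_n}\big(d(t,z^n(t))+d(t,x_j(t))\big)\to0\qquad\text{as }n\to\infty.
\]
For large $n$, the distance $|z^n(t)-x_j(t)|$ cannot equal $2R$ at any $t\ge t_n$. Indeed, the ball $B_{8R}(z^n(t))$ would then contain the mass $2m-o(1)$, while it contains $m+o(1)$. This distance tends to zero as $t\to\infty$. By continuity, it is less than $2R$ at $t=t_n$. This contradicts the assumption in \eqref{exh}.

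\step{Step 3. The remainder.} Fix $\lambda\in(0,1)$. Let $N\le J$ be any finite number such that $\max Q_{m_j}<\lambda/2$ for all $j>N$. Such numbers exist by \eqref{scal}. Choose cut-offs $\omega_j\in C_c^\infty$ equal to $1$ on the support of $Q_{m_j}$. For an arbitrary sequence $t_n\to\infty$, put
\[
\chi_n=1-\sum_{j\le N}\omega_j(\cdot-x_j(t_n)),\qquad f_n(t)=\chi_n\,b_\lambda(\rho(t_n+t)).
\]
For large $n$ we have $0\le f_n\le1$ and $\|f_n\|_1\le2M/\lambda$. For every $L>0$,
\begin{equation}\label{van}
\sup_{|t|\le3}\ \sup_{y\in\R^3}\int_{B_L(y)}f_n(t)\,dx\to0.
\end{equation}
To check this, take any centres $y_n$ and pass to a subsequence. If $y_n-x_j(t_n)$ is bounded for some $j$, the local limit is a translate of $Q_{m_j}$. It is removed by $\chi_n$ if $j\le N$, and by $b_\lambda$ if $j>N$. Otherwise the local limit is zero, by \eqref{exh}. This proves \eqref{van}.

Splitting the kernel of $\Rz$ at distance $L$ gives
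\[
\|\Rz f_n\|_\infty\le C\Big(\sup_y\int_{B_L(y)}f_n\Big)^{1/3}+\frac{CM}{\lambda L^2}.
\]
So $\Rz f_n\to0$ uniformly. Use $\ph=\psi\Rz f_n$ in \eqref{qs}, with $\psi\ge0$ and $\psi=1$ on $[-1,1]$. The norms on the right are bounded for fixed $\lambda$ and $N$, and $\Pi f_n\ge0$. Hence
\begin{equation}\label{prem}
\int_{-1}^1\!\int p(\rho(t_n+t))\,f_n\,dx\,dt\to0.
\end{equation}
In particular $\int_{-1}^1\|f_n\|_1\,dt\to0$. By \eqref{dtb}, $|\frac d{dt}\|f_n\|_1|\le C(\lambda,N)\sqrt D$. Therefore $\|f_n(0)\|_1\to0$. For $1<q<\gamma$, H\"older's inequality gives
\[
\|\chi_n\rho(t_n)\|_q^q\le\lambda^{q-1}M+C\|f_n(0)\|_1^{1-q/\gamma}.
\]
By (b), $\omega_j\,\rho(t_n,x_j(t_n)+\cdot)\to Q_{m_j}$ in $L^q$. We conclude that
\[
\limsup_{t\to\infty}\Big\|\rho(t)-\sum_{j\le N}Q_{m_j}(\cdot-x_j(t))\Big\|_q^q\le\lambda^{q-1}M.
\]
Since $\lambda$ is arbitrary, (c) follows. \qed

\subsection{The energy and the heat-conducting case}

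\begin{proof}[Proof of Theorem \ref{thm-main}(d)]
Let $U(\rho)=\int p(\rho)/(\gamma-1)$ and $W(\rho)=-\frac12\int\rho\Psi$. The quadratic form $W$ is continuous on $L^{6/5}$, and the interaction of two receding stars tends to zero. So (a) and (c) give
\[
W(\rho(t))\to\sum_jW(Q_{m_j}).
\]
By (a), (b) and lower semicontinuity on each ball $B_{R_{m_j}}(x_j(t))$,
\[
\liminf_{t\to\infty}U(\rho(t))\ge\sum_jU(Q_{m_j}).
\]
With \eqref{energy}, this gives $\sum\mathcal E(m_j)\le E_0$.

Next, \eqref{prem} and the convergence of the pressure in Lemma \ref{lem-local} yield
\[
\limsup_{t\to\infty}\int_t^{t+1}U(\rho)\,dt'\le\sum_jU(Q_{m_j})+C\lambda^{\gamma-1}\qquad\text{for every }\lambda\in(0,1).
\]
By \eqref{basic}, the kinetic energy is integrable in time. Hence $\int_t^{t+1}E\,dt'\to\sum\mathcal E(m_j)$.

If $E$ is non-increasing, it has the same limit. The kinetic energy then tends to zero, and $U(\rho(t))\to\sum U(Q_{m_j})$. So the $L^\gamma$ norms converge on each of the balls above, which gives strong convergence there. The internal energy outside the first $N$ balls tends to $\sum_{j>N}U(Q_{m_j})$. This proves (c) for $q=\gamma$.
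\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Put $\ell=(2\gamma-2)/(3\gamma-4)$. By (d) and \eqref{scal}, $J\ge1$ and
\[
|E_0|\le|\mathcal E(1)|\sum_jm_j^{1+\ell}\le|\mathcal E(1)|\,m_1^\ell M=|\mathcal E(M)|\,(m_1/M)^\ell.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-heat}]
Put $Z=\rho\theta^{-3/2}$. The $\theta$-derivative of $\theta^{5/2}P(Z)$ equals $\frac32\theta^{3/2}(\frac53P(Z)-ZP'(Z))$, which lies between $0$ and $C\rho$. Moreover $\theta^{5/2}P(Z)\to p_\infty\rho^{5/3}$ as $\theta\to0$. Hence
\[
p(\rho,\theta)=p_\infty\rho^{5/3}+\Pi,\qquad0\le\Pi\le C(\rho\theta+\theta^4).
\]
So $\Pi\in L^\infty(0,\infty;L^1)$, and
\[
\int_{B_1(y)}\Pi\le C\big(\|\rho\|_{6/5}+\|\theta\|_4^3\big)\|\theta\|_6.
\]
Let $\Ss_1=\Ss1_{\{\theta\le1\}}$ and $\Ss_2=\Ss1_{\{\theta>1\}}$. Then $\|\Ss_1\|_2\le C\|\nabla\uu\|_2$ and $\|\Ss_2\|_{3/2}\le C\|\theta\|_6\|\nabla\uu\|_2$. Thus \eqref{diss} holds with $D=C(\|\nabla\uu\|_2^2+\|\nabla\theta\|_2^2)$, and Theorem \ref{thm-main} applies.
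\end{proof}

\subsection{Spherically symmetric solutions}

We prove Theorem \ref{thm-rad}. It suffices to show that no mass escapes to infinity. Then every local limit along $(t_n,0)$ is radial and has mass $M$, so it equals $Q_M$, and the convergence is global in space. The argument is an Eulerian version of the classical one-dimensional bounds for the specific volume; compare \cite{DZ}.

In this subsection $r=|x|$. Put $\nu=\frac43\mu+\eta$, $D=\|\nabla\uu\|_2^2$ and $\mathrm D_t=\partial_t+\upsilon\partial_r$.

\step{Step 1. The integrated momentum equation.} Define
\[
\mm(t,r)=\int_{B_r}\rho\,dx,\qquad w(t,r)=\int_r^\infty\rho\upsilon\,ds,\qquad H(t,r)=g\int_r^\infty\frac{\rho\,\mm}{s^2}\,ds.
\]
By \eqref{basic} and the bound on the kinetic energy,
\begin{equation}\label{w}
|w|\le Cr^{-2}\min\{1,\sqrt D\}.
\end{equation}
Away from the origin, $\upsilon\in L^2_tL^\infty_\loc$. The continuity equation gives $\mathrm D_t\mm=0$. The momentum equation reads
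\[
\partial_t(\rho\upsilon)+\partial_r(\rho\upsilon^2+p)+\frac{2\rho\upsilon^2}r=\nu\,\partial_r\Div\uu-\frac{g\rho\mm}{r^2}.
\]
It says that the distribution
\[
\partial_tw-\rho\upsilon^2-p+\nu\Div\uu+H+\int_r^\infty\frac{2\rho\upsilon^2}s\,ds
\]
does not depend on $r$. Averaging over $L<r<L+1$ and letting $L\to\infty$ shows that it is zero. Hence $\partial_tw\in L^1_\loc$. Since $\upsilon\partial_rw=-\rho\upsilon^2$, we obtain
\begin{equation}\label{rad}
\nu\Div\uu+\mathrm D_tw\le p-H\qquad\text{a.e.}
\end{equation}
The functions $\mm$ and $w$ are locally bounded for $r>0$. Their time derivatives lie in $L^1_\loc$, and their radial derivatives in $L^2_tL^1_\loc$. By mollification, we may therefore multiply \eqref{ren} by smooth functions of $\mm$ and $w$ and use the product rule.

\step{Step 2. The volume of the dilute region.} Fix $y_*\in(M/2,M)$ and a time $T$. For $M/2\le y\le y_*$ let
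\[
\mathsf R(y)=2+\sup_{0\le t\le T}\min\{r:\mm(t,r)\ge y\}.
\]
This is finite because $\rho\in C([0,T];L^1)$. Below, constants may depend on $y_*$ but not on $T$.

Let $M/2\le y<y'\le y_*$ and $R=\mathsf R(y')$. Take a smooth $\phi$ with $0\le\phi\le1$, $\phi=1$ on $[0,y]$ and $\phi=0$ beyond $(y+y')/2$. Where $\phi(\mm)\neq0$ we have $r\le R$. Since $d\mm=4\pi s^2\rho\,ds$, we also have there
\[
H\ge\frac g{4\pi R^4}\int_{(y+y')/2}^{y'}z\,dz\ge2h,\qquad h:=\frac{gM(y'-y)}{32\pi R^4}.
\]
Define $\lambda$ by $K\lambda^\gamma=h$, and put
\[
\beta(z)=(1-z/\lambda)_+^3,\qquad b(z)=\beta(z)-z\beta'(z)\ge\beta(z).
\]
Both functions belong to $\mathcal B$, with norms independent of $\lambda$, and they vanish for $z\ge\lambda$. Let $\zeta$ be a radial cut-off with $\zeta=0$ on $B_1$ and $\zeta=1$ outside $B_2$. Set
\[
V(t)=\int\zeta\phi(\mm)\beta(\rho)\,dx,\qquad Y(t)=\int\zeta\phi(\mm)b(\rho)\,w\,dx.
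\]
By \eqref{w}, $|Y|\le CR$. By \eqref{ren},
\begin{align*}
V'&=\int\zeta\phi\,b\Div\uu+\int\phi\,\beta\,\uu\cdot\nabla\zeta,\\
Y'&=\int\zeta\phi\,b\,\mathrm D_tw+\int\zeta\phi\,(b-\rho b')\,w\Div\uu+\int\phi\,b\,w\,\uu\cdot\nabla\zeta.
\end{align*}
The last term in $V'$ is $O(\sqrt D)$. The last two terms in $Y'$ are $O(D)$, by \eqref{w} and because $r^{-2}\in L^2(\R^3\setminus B_1)$. Where $\phi(\mm)b(\rho)\neq0$, we have $p-H\le-h$. So \eqref{rad} gives
\[
(\nu V+Y)'\le-hV+C(\sqrt D+D)\le-\frac h\nu(\nu V+Y)+ChR+C(\sqrt D+D).
\]
The initial value of $\nu V+Y$ is bounded by a constant depending on $y_*$. We integrate and use the Cauchy--Schwarz inequality for the term $\sqrt D$:
\[
\sup_{t\le T}V(t)\le C\big(R+h^{-1/2}\big).
\]

\step{Step 3. Conclusion.} We have $\beta(\rho)\ge1/8$ where $\rho\le\lambda/2$, and the set $\{\rho>\lambda/2\}$ has volume at most $2M/\lambda$. Therefore
\[
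\mathsf R(y)^3\le C\Big(1+\sup_{t\le T}V+\lambda^{-1}\Big)\le C\Big(R+(y'-y)^{-1/2}R^2+(y'-y)^{-1/\gamma}R^{4/\gamma}\Big).
\]
Since $4/\gamma<3$, Young's inequality gives, with some $\ell=\ell(\gamma)>0$,
\[
\mathsf R(y)^3\le\tfrac12\mathsf R(y')^3+C(y'-y)^{-\ell}.
\]
By Lemma \ref{lem-iter}, $\mathsf R(y)$ is bounded independently of $T$, for each $y<y_*$. As $y_*<M$ is arbitrary, the family $\{\rho(t)\}_{t\ge0}$ is tight. This proves Theorem \ref{thm-rad}. \qed

\appendix
\section{Some auxiliary lemmas}

\begin{lemma}[Static states]\label{lem-class}
Let $\gamma>3/2$, and let $0\le Q\in L^1\cap L^\gamma(\R^3)$ solve \eqref{static} in distributions. Then $Q$ is a translate of $Q_m$, with $m=\int Q$.
\end{lemma}

\begin{proof}
We first show that $Q$ is bounded. Suppose $Q\in L^s$ with $3/2<s<3$. Its field lies in $L^{3s/(3-s)}$. So \eqref{static} and the Sobolev inequality for $p(Q)$ give $Q\in L^{s_1}$, where
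\[
\frac1{s_1}=\frac2\gamma\Big(\frac1s-\frac13\Big).
\]
For $1/3\le1/s\le2/3$, the difference $1/s-1/s_1$ is at least $\min\{\frac13,\frac23(1-\frac1\gamma)\}>0$. After finitely many steps, $Q\in L^s$ for some $s>3$; if the value $3$ occurs, we lower it slightly. Then the field is bounded and $\nabla p(Q)\in L^s$. Hence $p(Q)$ is bounded, and therefore Lipschitz.

We now use \cite[Theorem 2.2]{CHVY}. For the attractive Newtonian kernel in $\R^3$, it states that a non-negative solution $Q\in L^1\cap L^\infty$ of \eqref{static} with $Q^\gamma\in H^1_\loc$ is radially non-increasing up to a translation. No connectedness of the support is assumed.

If $Q\neq0$, the set $\{Q>0\}$ is thus a ball or the whole space. On it, the enthalpy $\frac{K\gamma}{\gamma-1}Q^{\gamma-1}$ differs from the potential by a constant. So it is a regular radial solution of the Lane--Emden equation of index $1/(\gamma-1)<2$. Such a solution is determined by its central value and has a finite first zero \cite{Chandra}. By \eqref{scal}, the central value is determined by the mass.
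\end{proof}

\begin{lemma}[Iteration lemma]\label{lem-iter}
Let $f\ge0$ be bounded on $[y_0,y_*]$. Assume that $f(y)\le\frac12f(y')+A(y'-y)^{-\ell}$ whenever $y_0\le y<y'\le y_*$. Then $f(y)\le C(\ell)A(y_*-y)^{-\ell}$ for $y_0\le y<y_*$.
\end{lemma}

See \cite[Chapter V, Lemma 3.1]{Giaq} for the proof.

\end{document}
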